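\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=20mm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\setlist[enumerate]{label=\textup{(\arabic*)},leftmargin=2.6em}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Bad}{Bad}
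\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\Qp}{\mathbb Q_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\OO}{\mathcal O}
\newcommand{\Oh}{\widehat{\mathcal O}}
\newcommand{\TT}{\mathbb T}
\newcommand{\BB}{\mathbb B}
\newcommand{\Dol}{\mathrm{Dol}}
\newcommand{\un}{\mathrm u}
\newcommand{\wt}{\widetilde}

\title{A Perfectoid Shafarevich Theorem for Linear Fundamental Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a $p$-adic counterpart of the linear Shafarevich theorem, with
perfectoid spaces in place of Stein spaces. Let $X$ be a smooth
projective variety over $\C\simeq\Cp$. If $X$ carries a large semisimple
complex local system, then for every prime $p$ it has a torsor under a
compact $p$-adic Lie group which is represented by a perfectoid space.
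If $\pi_1(X(\C))$ has a faithful semisimple representation, then the
profinite \'etale universal cover of $X$ is proper over a perfectoid
space, and it is perfectoid exactly when the complex universal cover is
Stein. Without semisimplicity, both statements hold for all but finitely
many $p$. The link between the complex and $p$-adic sides is the
geometric Sen map.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Complex motivation}
Let $X$ be a connected smooth projective complex variety, with
fundamental group $\pi$ and universal cover $X^\un$. Shafarevich asked
whether $X^\un$ is holomorphically convex, that is, proper over a Stein
space. Eyssidieux proved this when $\pi$ has a faithful semisimple
complex representation \cite{Eys}. Eyssidieux, Katzarkov, Pantev and
Ramachandran proved it for all linear $\pi$ \cite{EKPR}. A counterexample
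in the absence of linearity has recently been announced \cite{OAI}.
A representation $\rho$ of $\pi$ is called \emph{large} if
$\rho(\pi_1(Y))$ is infinite for every nonconstant morphism $Y\to X$ from
a connected smooth projective variety. When $\rho$ is faithful, it
follows from \cite{EKPR} that
\[
 X^\un\text{ is Stein}\quad\Longleftrightarrow\quad\rho\text{ is large}.
\]

Now fix a prime $p$ and any field isomorphism $\iota:\C\to\Cp$. Let $X_p$
be the resulting rigid analytic variety. Its universal cover is the
diamond
\[
 X_p^\un=\varprojlim_{X'\to X}(X'_p)^\diamond,
\]
the limit being over pointed connected finite \'etale covers
\cite[Definition~4.6]{Heu1}. Bellovin, Cai and Howe ask which profinite
\'etale covers of a rigid space are perfectoid
\cite[Question~1.1]{BCH}. For the universal cover, the complex picture
suggests an answer.

\begin{question}\label{q:main}
Is $X_p^\un$ proper over a perfectoid space? Is it perfectoid exactly
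when $X^\un$ is Stein?
\end{question}

Perfectoidness of $X_p^\un$ is known for abelian varieties and curves of
positive genus \cite{BGH}, for varieties with globally generated
$1$-forms \cite{BCH}, and for compact Shimura varieties of pre-abelian
type \cite{Sch15,HJ}. Recent preprints treat the remaining Shimura
varieties at large primes \cite{Par,CS}. These results rest on a group
law, a moduli interpretation or a special integral model.

A general tool is the geometric Sen map of a $p$-adic Lie torsor,
constructed by Pan for curves and by Rodr\'\i guez Camargo in all
dimensions. The latter conjectured that its surjectivity is equivalent
to perfectoidness \cite[Conjecture~3.3.5]{RC}. Tongmu He showed that
surjectivity gives perfectoid stalks \cite{He}. Qiu and Yu found a
perfectoid torsor whose Sen map is not surjective, and showed that over
a curve the Sen map of a perfectoid torsor is generically
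surjective \cite{QY}.

There are two difficulties in applying this tool to
Question~\ref{q:main}. First, a complex representation need not be
$p$-adically bounded. Even a bounded one with infinite image can have
zero Sen map, as the unramified $\Zp$-tower of an ordinary elliptic curve
shows. Second, there may be no torsor at all with surjective Sen map.
Let $X\subset A\times\mathbb P^1$ be a general very ample hypersurface of
degree two over an abelian surface $A$. Then $X\to A$ is finite and
$\pi=\pi_1(A)$, so $X^\un$ is Stein. But all torsors come from $A$, so
their Sen maps degenerate along the ramification curve.

\subsection{Large local systems give perfectoid torsors}
In Definition~\ref{def:bad} we attach to $\pi$ and an integer $n$ a
finite set of primes $\Bad(\pi,n)$. For a representation
$\rho:\pi\to\GL_n(\C)$, consider the condition
\begin{equation}\label{eq:star}
 \rho\text{ is semisimple,}\quad\text{or}\quad p\notin\Bad(\pi,n).
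 \tag{$*$}
\end{equation}

\begin{introtheorem}[= Theorem~\ref{thm:large}]\label{intro:large}
Suppose that $\pi$ has a large representation $\rho$ satisfying
\eqref{eq:star}. Then $X_p$ has a perfectoid profinite \'etale torsor
under a compact $p$-adic Lie group. In particular, $X_p^\un$ is a
perfectoid space.
\end{introtheorem}

The hypothesis concerns only the complex variety. We assume nothing
about the field of definition of $X$ or its reduction at $p$, and
$\rho$ need not be integral, rigid or of geometric origin. The theorem
applies at every prime to each compact quotient of a bounded symmetric
domain by a torsion-free lattice, arithmetic or not. It also applies at
every prime to each $X$ carrying a polarized integral variation of Hodge
structure with finite period map.

\subsection{The perfectoid Shafarevich theorem}
Our main result answers Question~\ref{q:main} for linear fundamental
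groups, subject to \eqref{eq:star}.

\begin{introtheorem}[= Theorem~\ref{thm:shaf}]\label{intro:shaf}
Suppose that $\pi$ has a faithful representation $\rho$ satisfying
\eqref{eq:star}. Then there is a proper surjection with connected fibres
from $X_p^\un$ to a perfectoid space. Moreover,
\[
 X^\un_p\text{ is perfectoid}\quad\Longleftrightarrow\quad
 X^\un\text{ is Stein}.
\]
\end{introtheorem}

The perfectoid space in question is the $p$-adic universal cover of the
Shafarevich variety of a finite \'etale cover of $X$. So the same
algebraic morphism underlies the Cartan--Remmert reduction of $X^\un$
and the perfectoid reduction of $X^\un_p$.

\subsection{Sen maps, monodromy and stratifications}
Each of the two difficulties above is met by a separate theorem.
Heuer's $p$-adic Simpson correspondence \cite{Heu3} attaches an algebraic
Higgs bundle to each representation $\pi\to\GL_r(\Zp)$. Its Higgs field
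is an algebraic form of the Sen map. Through $\iota$ we regard it as a
complex Higgs bundle. We call a holomorphic disc in $X$ \emph{Sen-null}
if all these Higgs fields pull back to zero on it.

\begin{introtheorem}[= Theorem~\ref{thm:disc}]\label{intro:disc}
Let $Y$ be a resolution of the Zariski closure of a Sen-null disc.
Then $\rho(\pi_1(Y))$ is finite for every $\rho$ satisfying
\eqref{eq:star}.
\end{introtheorem}

The essential image of the $p$-adic Simpson functor is the subject of
\cite[Question~1.3]{Heu3}, and we use no description of it. We first
show that the Sen-null condition spreads over whole components of the
complex Dolbeault moduli space. The variations of the spectral $1$-forms
on such a component fill out the holomorphic part of a rational Hodge
structure. This forces the $p$-adic local systems of a given rank to have
only finitely many irreducible restrictions to $Y$. By companions and
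counting, these account for all complex ones. Their sum is an integral
variation of Hodge structure whose period map is constant.

\begin{introtheorem}[= Theorem~\ref{thm:criterion}]\label{intro:criterion}
Let $S$ be a rigid space without boundary over $\Cp$, with a finite
stratification by smooth Zariski locally closed subspaces. A torsor over
$S$ under a compact $p$-adic Lie group is perfectoid if its restriction
to each stratum has surjective Sen map.
\end{introtheorem}

On a single stratum, we choose toric coordinates in which the Sen map is
nearly constant. On small polydiscs the torsor then agrees with the toric
tower to high order, which yields elements of almost unit trace in the
tilt. A weighted Cousin argument joins the strata.

\begin{remark}
Throughout, a tower is called perfectoid when its diamond is represented
by a perfectoid space. This is the diamondian notion of
\cite[Definition~2.2]{QY}. We do not assert that functions of finite
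level are dense, a property which can be lost under ramified finite
pullback \cite[Remark~5.5]{BCH}. We also leave open the primes in
$\Bad(\pi,n)$ when $\rho$ is not semisimple. Emptiness of this set would
be a version, for cohomology jump loci, of the integrality conjectures
discussed in \cite[\S1.3]{LL}.
\end{remark}

\medskip
\noindent\textbf{Notation and conventions.}
Rigid spaces are separated and defined over $C=\Cp$ unless stated
otherwise. Their points, neighbourhoods and boundary are those of the
associated Berkovich space \cite{Ber}. The analytification of a proper
algebraic space exists \cite{CT}, and it has no boundary because it is
\'etale locally the analytification of a scheme. We write
$\Oh,\Oh^+,\OO^\flat,\OO^{\flat+}$ for the completed structure sheaves
and their tilts, and take their cohomology on the $v$-site. Put
$\varpi=p^\flat$. The symbol $\|\cdot\|$ is the supremum norm, and
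radii lie in $p^\Q$. A compatible system
$\epsilon=(1,\zeta_p,\dots)$ of roots of unity trivializes Tate twists
and identifies the group of the toric tower of $\TT^d$ with
$\Gamma=\Zp^d$. Put $\Gamma_m=p^m\Gamma$. Compact $p$-adic Lie groups are
viewed as closed subgroups of some $\GL_r(\Zp)$.

\addtocontents{toc}{\protect\setcounter{tocdepth}{-1}}
\section*{Sources of the methods and statement on the use of AI}
The division into a moving, a rigid and a unipotent part follows
\cite{Eys,EKPR}. Counting local systems by means of companions is due to
Esnault and Groechenig \cite{EG}, and Lemma~\ref{lem:companions} is a
relative form of the argument of de Jong and Esnault \cite{dJE}.
Lemma~\ref{lem:spectral} expresses the complete integrability of the
Hitchin map, which Arapura studied in higher dimension \cite{Ara}.
Trace elements go back to Tate \cite{Tate}. The auxiliary equation in
Lemma~\ref{lem:chart} is modelled on one used by Colmez \cite{Col}, and
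the weights in Subsection~\ref{ss:glue} imitate those of complex
$L^2$-methods. This paper was written by an AI system.
\addtocontents{toc}{\protect\setcounter{tocdepth}{1}}

\section{Perfectoid towers, Sen maps and Higgs bundles}
This section collects a cohomological test for perfectoidness, the local
formula for the Sen map, and the properties of the $p$-adic Simpson
functor that we need.

\subsection{Reminders on perfectoid towers}
A \emph{tower} over a rigid space $U$ is a cofiltered system of finite
\'etale surjective covers $U_i\to U$. We identify it with the diamond
$\wt U=\varprojlim U_i^\diamond$, and write $\wt V$ for its pullback along
$V\to U$. Rational subsets, Zariski closed subsets and profinite \'etale
covers of affinoid perfectoid spaces are affinoid perfectoid; see
\cite[Theorems~6.3 and~7.9]{Sch12} and \cite[Lemma~2.2.2]{Sch15}. On an
affinoid perfectoid space, $\OO^\flat$ is acyclic and $\OO^{\flat+}$ is
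almost acyclic \cite[Proposition~8.8]{Sch17}.

An affinoid $U$ is Zariski closed in a rational subset of some torus.
Pulling back the toric tower gives an affinoid perfectoid
$\Gamma$-torsor $\Spa(A,A^+)\to\wt U$. For any such torsor, the
Cartan--Leray spectral sequence gives
\begin{equation}\label{eq:CL}
 H^i(\wt U,\OO^\flat)=H^i(\Gamma,A^\flat),\qquad
 H^i(\wt U,\OO^{\flat+}/\varpi^b)\overset{a}{=}
 H^i(\Gamma,A^{\flat+}/\varpi^b),
\end{equation}
where $\overset a=$ denotes an almost isomorphism.

\begin{lemma}\label{lem:test}
For a tower over an affinoid $U$, the following are equivalent.
\begin{enumerate}
\item $\wt U$ is affinoid perfectoid.
\item $H^i(\wt U,\OO^\flat)=0$ for $i>0$.
\item For some rational $0<a<b$, the element $\varpi^a$ kills
$H^i(\wt U,\OO^{\flat+}/\varpi^b)$ for all $i>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clearly (1) implies (2) and (3). Consider the Koszul complex computing
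$H^*(\Gamma,A^{\flat+})$. Under (2), its higher cohomology is killed by a
power of $\varpi$, by the open mapping theorem. The same holds under (3).
Indeed, for $a<a'<b$, a cocycle $z$ of positive degree satisfies
$\varpi^{a'}z=dw+\varpi^bz'$ with $z'$ a cocycle, and iteration shows that
$\varpi^{a'}z$ is a coboundary. Frobenius acts bijectively on the
cohomology, so in both cases $H^i(\Gamma,A^{\flat+})$ is almost zero for
$i>0$.

The pair $((A^\flat)^\Gamma,(A^{\flat+})^\Gamma)$ is perfect, uniform and
complete, hence perfectoid. Its untilt $(B,B^+)$ over $C$ maps to
$(A^\Gamma,(A^+)^\Gamma)$. By the vanishing just proved, the composite
\[
 B^+/p\longrightarrow (A^+)^\Gamma/p\hookrightarrow(A^+/p)^\Gamma
\]
is injective and almost surjective. Hence
$(B,B^+)=(A^\Gamma,(A^+)^\Gamma)$. There is a natural map
$q:\wt U\to\Spa(B,B^+)$, and the maps $\OO(U_i)\to B$ give a map $r$ in
the other direction with $rq=\mathrm{id}$. Then $(qr)q=q$. Since $B\to A$
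is injective, $qr=\mathrm{id}$.
\end{proof}

\begin{corollary}\label{cor:descent}
Let $U'\to U$ be a finite \'etale surjection of affinoids. If $\wt U'$ is
affinoid perfectoid, so is $\wt U$.
\end{corollary}

\begin{proof}
We may assume that $U'\to U$ is a torsor under a finite group $Q$. This
group acts freely on the geometric points of $\wt U'$, so
$\OO^\flat(\wt U')$ is a Galois extension of its ring of invariants.
Thus $H^i(\wt U,\OO^\flat)=H^i(Q,\OO^\flat(\wt U'))=0$ for $i>0$.
\end{proof}

\begin{definition}
A tower is \emph{perfectoid near} a point $x$ if $\wt N$ is affinoid
perfectoid for some affinoid neighbourhood $N$ of $x$.
\end{definition}

In that case the same holds for all sufficiently small Laurent
neighbourhoods of $x$ in any other affinoid neighbourhood $N'$. Indeed,
they are Laurent domains in a fixed Laurent neighbourhood $N''\subset N$
with $N''\subset N'$. An \'etale morphism of Berkovich spaces is locally
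finite \'etale. By Corollary~\ref{cor:descent}, perfectoidness near $x$
can therefore be checked on an \'etale neighbourhood of $x$.

\subsection{The geometric Sen map}
Let $S$ be smooth, let $G\subset\GL_r(\Zp)$ have Lie algebra
$\mathfrak g$, and let $\wt S\to S$ be a $G$-torsor. Every pro-\'etale
vector bundle $\mathcal V$ on $S$ has a canonical Higgs field
$\theta_{\mathcal V}$, and the torsor has a Sen map
$\mathfrak g^\vee\otimes\Oh\to\Omega^1_S\otimes\Oh$ over $\wt S$. Both
commute with pullback along morphisms of smooth spaces
\cite[Theorems~3.3.2 and~3.3.4]{RC}. We view the Sen map as a
$\mathfrak g$-valued $1$-form $\Theta$ on $\wt S$. It equals
$\theta_{\mathcal V}$ for the bundle attached to $G\subset\GL_r(\Zp)$. So
the Sen map is surjective exactly when this Higgs field is injective on
the tangent space at each geometric point.

Let $V\subset S$ be an affinoid with a map $(T_1,\dots,T_d):V\to\TT^d$
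which is finite \'etale over a rational subset. Let $V_\infty$ be its
toric tower, and write
\[
 \wt V\times_VV_\infty=\Spa(A,A^+),\qquad
 \Theta=\sum_j\Theta_j\otimes d\log T_j.
\]
If $G$ is small enough, $\mathcal V(V_\infty)$ descends to a finite
projective module on a finite layer of $V_\infty$. The $\Theta_j$ are
obtained by differentiating the action of $\Gamma$ on that module; see
\cite[Theorem~2.4.4 and Proposition~3.2.3]{RC} or \cite[\S2.2]{QY}.
After shrinking $V$ around a given point, the module is free. A basis
is a matrix $P\in\GL_r(A)$ such that
\begin{equation}\label{eq:period}
 (g,\gamma)P=g^{-1}\exp\Bigl(\sum_j\gamma_j\Theta_j\Bigr)P
\end{equation}
for $(g,\gamma)$ in an open subgroup of $G\times\Gamma$, and this
subgroup fixes each $P^{-1}\Theta_jP$. We normalize the sign of $\Theta$
by \eqref{eq:period}.

\subsection{The \texorpdfstring{$p$}{p}-adic Simpson functor}
Fix a continuous splitting of $\log:1+\mathfrak m_C\to C$ and a ring
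homomorphism $C\to B_{\mathrm{dR}}^+/\xi^2$ splitting the projection.
Base change along the latter lifts all projective $C$-varieties and all
morphisms between them. These are the choices needed in the next theorem.

\begin{theorem}[Heuer]\label{thm:heuer}
Let $X$ be a connected smooth projective $C$-variety.
\begin{enumerate}
\item There is a $C$-linear exact tensor equivalence
$\mathcal V\mapsto(E,\theta)$ from pro-\'etale vector bundles on $X$ to
Higgs bundles on $X$, compatible with pullback. Pro-\'etale locally,
$(\mathcal V,\theta_{\mathcal V})\simeq(E\otimes\Oh,\theta)$. If
$\theta=0$, then $\mathcal V=E\otimes\Oh$.
\item It induces a fully faithful exact tensor functor $\Phi$ from
continuous finite-dimensional $C$-representations of
$\pi_1^{\text{\rm\'et}}(X)$ to Higgs bundles. The essential image of
$\Phi$ is closed under extensions.
\item On a curve, every Higgs line bundle of degree zero lies in the
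essential image of $\Phi$.
\end{enumerate}
\end{theorem}

Part (1) is \cite[Theorem~1.1]{Heu3}, together with the construction in
\cite[\S1.4]{Heu3} as a twist by an invertible module over the algebra
generated by the Higgs field. Part (2) follows from
\cite[Proposition~4.9 and Theorem~5.2]{Heu1}: representations correspond
to the bundles that are trivial on the universal cover, where
$H^0(\Oh)=C$ and $H^1(\Oh)=0$. Part (3) is a case of
\cite[Theorem~1.1]{Heu2}.

\begin{proposition}\label{prop:stable}
The rational Chern classes of $\Phi(W)$ vanish. If $W$ is irreducible,
then $\Phi(W)$ is slope stable.
\end{proposition}

\begin{proof}
Put $(E,\theta)=\Phi(W)$. For the first claim we may pull back along a
generically finite surjection. So we may assume that $W$ has pro-$p$
monodromy. Commuting matrices over an algebraically closed field have a
common flag, so we may also assume that $E$ has a full flag of Higgs
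subbundles, with quotients $(L_i,\eta_i)$. Let $\mathcal L_i$ be the
pro-\'etale line bundle corresponding to $(L_i,\eta_i)$, and fix a prime
$\ell\ne p$. We have
$(L_i,\eta_i)=(L_i,0)\otimes(\OO,\ell^{-k}\eta_i)^{\otimes\ell^k}$. Hence
$\mathcal L_i$ and $L_i$ have the same Kummer class $c_i$ in
$H^2(X,\mu_{\ell^k})$.

On the pro-$p$ cover trivializing $W$, the flag with quotients
$\mathcal L_i$ is a flag in a trivial bundle. It is therefore pulled back
from a flag variety, and $\prod(1+c_i)=1$ on that cover. By continuity of
\'etale cohomology \cite[Proposition~14.9]{Sch17}, the identity holds on a
finite cover of $p$-power degree, hence on $X$. As $k$ is arbitrary, the
$\ell$-adic Chern classes of $E$ vanish.

A general complete intersection curve has fundamental group surjecting
onto that of $X$, so it suffices to prove stability on a curve. Let
$F\subset E$ be a Higgs subbundle of rank $0<r<\dim W$ and degree
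$\ge0$. Choose a Higgs line subsheaf $L\subset\det F$ of degree zero.
Then $L=\Phi(\chi)$ for a character $\chi$. The wedge product
$E\otimes L\to\bigwedge^{r+1}E$ has kernel $F\otimes L$, and it comes from
a morphism of representations. So $W\otimes\chi$ has a subrepresentation
of dimension $r$, a contradiction.
\end{proof}

\section{Perfectoidness from stratified Sen surjectivity}
Here we establish Theorem~\ref{intro:criterion}, in the following form.

\begin{theorem}\label{thm:criterion}
Let $S$ be a rigid space without boundary, and let $\wt S\to S$ be a
torsor under a compact $p$-adic Lie group. Suppose that there are reduced
Zariski closed subspaces
$S_{\mathrm{red}}=Z_0\supset Z_1\supset\dots\supset Z_l=\varnothing$ such
that each $Z_i\setminus Z_{i+1}$ is smooth and the restriction of the
torsor to it has surjective Sen map. Then $\wt S$ is perfectoid near every
point. In particular it is a perfectoid space.
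\end{theorem}

\subsection{Two gluing lemmas}\label{ss:glue}
Given a function $f$ on a space $\mathcal P$ and a closed interval $I$,
write $\mathcal P_I$ for the rational subset where $|f|\in I$.

\begin{lemma}\label{lem:split}
Let $\mathcal P$ be affinoid perfectoid, $f\in\Oh(\mathcal P)$, $t>0$,
$\lambda>1$ and $k\in\Z[1/p]$. Assume that $k=0$ or that $f$ is a unit.
Every $y\in\OO^\flat(\mathcal P_{\{t\}})$ can be written as $y_1+y_2$,
where
\[
 y_1\in\OO^\flat(\mathcal P_{[0,t]}),\qquad
 y_2\in\OO^\flat(\mathcal P_{[t,\infty)}),\qquad
 |y_i|\le\lambda\|y\|\,(|f|/t)^k
\]
at all rank-one points.
\end{lemma}

\begin{proof}
For $k=0$ this is almost acyclicity of $\OO^{\flat+}$. If $f$ is a unit,
the approximation lemma \cite[Corollary~6.7]{Sch12} gives a unit
$f'\in\OO^\flat(\mathcal P)$ with $|f'|=|f|$. Split $f'^{-k}y$ and
multiply by $f'^k$.
\end{proof}

\begin{lemma}\label{lem:wide}
A tower over an affinoid $U$ which is perfectoid near every point of $U$
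is affinoid perfectoid.
\end{lemma}

\begin{proof}
We first treat a cover by two sets. Let $f\in\OO(U)$ and $0<r<s$, and
suppose that $\wt U_{[0,s]}$ and $\wt U_{[r,\infty)}$ are affinoid
perfectoid. Rescale $f$ so that $r=1/s$, and put
$\OO_I=\OO^\flat(\wt U_I)$. By Mayer--Vietoris and
Lemma~\ref{lem:test}, it suffices to show
\begin{equation}\label{eq:cousin}
 \OO_{\{1\}}=\OO_{[0,1]}+\OO_{[1,\infty)}.
\end{equation}
Fix $\lambda>1$ with $\lambda^2<s$, and let $y\in\OO_{\{1\}}$. Apply
Lemma~\ref{lem:split} on $\wt U_{[r,s]}$ with $k=1$, then on
$\wt U_{[0,s]}$ with $k=0$, and then on $\wt U_{[r,\infty)}$ with $k=2$:
\begin{align*}
 y&=y_1+y_2\ \text{ on }|f|=1,& y_1&\in\OO_{[r,1]},& y_2&\in\OO_{[1,s]},&
   |y_i|&\le\lambda\|y\|\,|f|,\\
 y_1&=z_0+z_1\ \text{ on }|f|=r,& z_0&\in\OO_{[0,r]},& z_1&\in\OO_{[r,s]},&
   |z_i|&\le\lambda^2\|y\|/s,\\
 y_2&=z_2+z_3\ \text{ on }|f|=s,& z_2&\in\OO_{[r,s]},& z_3&\in\OO_{[s,\infty)},&
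   |z_i|&\le\lambda^2\|y\|\,|f|^2/s.
\end{align*}
The sections $z_0$ and $y_1-z_1$ glue to $a\in\OO_{[0,1]}$. The sections
$y_2-z_2$ and $z_3$ glue to $b\in\OO_{[1,\infty)}$. Since $f$ is bounded,
$\|a\|$ and $\|b\|$ are at most a fixed multiple of $\|y\|$. On $|f|=1$,
the remainder $y-a-b=z_1+z_2$ has norm at most $(\lambda^2/s)\|y\|$.
Iteration proves \eqref{eq:cousin}.

In general, each $x\in U$ has a Laurent neighbourhood
$N_x=\{|f_i|\le s_i,\ |f_j|\ge r_j\}$, with strict inequalities at $x$,
over which the tower is affinoid perfectoid. Choose
$|f_i(x)|<r_i<s_i$ and $r_j<s_j<|f_j(x)|$. Finitely many of the open sets
$N'_x=\{|f_i|<r_i,\ |f_j|>s_j\}$ cover $U$. List all triples $(f,r,s)$
that occur in them. Impose, for each triple, one of the two conditions
$|f|\le s$ and $|f|\ge r$. If the resulting domain meets $N'_x$, it is
contained in $N_x$. So the tower over each such domain is affinoid
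perfectoid. The case of two sets now removes the conditions one triple at
a time.
\end{proof}

\begin{lemma}\label{lem:zariski}
Let $\wt U$ be a tower over an affinoid, and let $Z=V(f_1,\dots,f_l)$. If
$\wt Z$ and all $\wt U(|f_i|\ge r)$, $r>0$, are affinoid perfectoid, then
so is $\wt U$.
\end{lemma}

\begin{proof}
The subspace $V(f_1)$ satisfies the hypothesis for $f_2,\dots,f_l$. By
induction we may assume $Z=V(f)$. Put $\mathcal F=\OO^{\flat+}/\varpi$.
In an affinoid perfectoid space, the ring of integral functions on
$\{f=0\}$ is the completed colimit of those on the sets $\{|f|\le r\}$.
So \eqref{eq:CL} gives
\[
 \varinjlim_{r\to0}H^i(\wt U_{[0,r]},\mathcal F)\overset a=
 H^i(\wt Z,\mathcal F).
\]
Let $\alpha\in H^i(\wt U,\mathcal F)$ with $i>0$, and let $\delta>0$ be
rational. For small $r$, the class $\varpi^\delta\alpha$ vanishes on
$\wt U_{[0,r]}$ and on $\wt U_{[r,\infty)}$. Hence it comes from
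$H^{i-1}(\wt U_{\{r\}},\mathcal F)$, which is almost zero if $i>1$.

If $i=1$, then $\varpi^{2\delta}\alpha$ comes from some
$y\in\OO^{\flat+}(\wt U_{\{r\}})$. Choose $k>0$ so small that
$(\|f\|/r)^k<|\varpi|^{-\delta}$, and then $r'<r$ with
$(r'/r)^k<|\varpi|$. Apply Lemma~\ref{lem:split} on $\wt U_{[r',\infty)}$
with this $k$ and $\lambda=|\varpi|^{-\delta}$, giving $y=y_1+y_2$. Both
$\varpi^{2\delta}y_i$ are integral. The first vanishes modulo $\varpi$ on
$|f|=r'$, so it extends by zero to a section of $\mathcal F$ on
$\wt U_{[0,r]}$. Thus $\varpi^{4\delta}\alpha=0$, and
Lemma~\ref{lem:test} applies.
\end{proof}

\subsection{Monodromy on small polydiscs}
In this subsection and the next, $S$ is smooth of dimension $d\ge1$ and
without boundary, $\wt S\to S$ is a $G$-torsor with surjective Sen map,
and $x\in S$. Fix an integer $N$ with
\begin{equation}\label{eq:N}
 p^N\ge10\,d(d+1)p^3.
\end{equation}

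\begin{lemma}\label{lem:chart}
After passing to an \'etale neighbourhood of $x$ and reducing the torsor
to an open subgroup, the following exist: a basis $e_1,\dots,e_h$ of
$\mathfrak g$, spanning a lattice $\mathfrak l$, and an affinoid
neighbourhood $V$ of $x$, finite \'etale over a rational subset of
$\TT^d$, such that
\begin{equation}\label{eq:adapted}
 \Theta_j-e_j\in p^N\mathfrak l\otimes\Oh^+(\wt V)\qquad(1\le j\le d).
\end{equation}
\end{lemma}

\begin{proof}
Let $K$ be a completed algebraic closure of $\mathcal H(x)$, and lift $x$
to a $K$-point $\tilde x$ of $\wt S$. We claim that for every
$\omega\in\Omega^1_S\otimes K$ there are functions $z$ on \'etale
neighbourhoods with $(z,dz)$ arbitrarily close to $(0,\omega)$ at
$\tilde x$. The values of such functions are dense in $K$. So we may assume
$\omega=\sum a_i\,dt_i$, with $a_i,t_i$ such functions and
$|t_i(\tilde x)|\le1$. The equation
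\[
 w_i^{p^{2n}}+p^nw_i=t_i
\]
is \'etale at $\tilde x$. There $|w_i|\le1$ and
$p^ndw_i=(1+O(p^n))\,dt_i$. The functions $z=p^n\sum a_iw_i$ prove the
claim as $n\to\infty$.

Write $\Theta=\sum e_i\otimes\omega_i$ for a basis $e_i$ of
$\mathfrak g$. By surjectivity we may assume that
$\omega_1,\dots,\omega_d$ form a basis at $\tilde x$, and we declare it
orthonormal. Rescale the $e_i$ with $i>d$ so that
$|\omega_i|<|p|^N$ at $\tilde x$. For $j\le d$ choose $z_j$ with
$|z_j|<|p|^2$ and $|dz_j-\omega_j|<|p|^N$ at $\tilde x$, and put
$T_j=\exp z_j$. Since $S$ has no boundary, $(T_j)$ is \'etale at $x$,
hence finite \'etale between suitable affinoid neighbourhoods. The
inequalities in \eqref{eq:adapted} hold strictly at $\tilde x$. So they
hold on the preimage of a neighbourhood of the image of $\tilde x$ at some
finite level of the torsor. We pass to that level and shrink.
\end{proof}

Put $e(\gamma)=\sum_{j\le d}\gamma_je_j$ for $\gamma\in\Gamma$, and
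$G_m=\exp(p^m\mathfrak l)$ for large $m$. Going further up the torsor and
shrinking $V$, we may assume that $G=G_{m_0}$ is uniform and that $P$ as
in \eqref{eq:period} exists.

Fix a complete algebraically closed field $C'\supset C$ so large that every
rank-one point of $\Spa(A,A^+)$ underlies a $C'$-point. Let $\tilde y$ be
a $C'$-point, with image $y$ in $V$. By Hensel's lemma, for $k$ large
independently of $y$, the polydisc
\[
 \BB_k=\{|T_j/T_j(y)-1|\le|p|^k,\ 1\le j\le d\}
\]
lifts uniquely to $V_{C'}$ through $y$. Let $\wt\BB_k$ be the connected
component of $\tilde y$ in the $(G\times\Gamma)$-torsor over $\BB_k$, and
let $\Pi_k\subset G\times\Gamma$ be its stabilizer.

We use two facts about the unit polydisc $\BB$ over $C'$, with which we
identify each $\BB_k$ by rescaling.
\begin{enumerate}[label=\textup{(B\arabic*)}]
\item Every class in $H^1(\BB,\Z/p^M)$ is the Kummer class $\kappa(u)$ of
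a unit $u$ with $u(0)=1$. This holds because $\operatorname{Pic}\BB=0$.
\item The Hodge--Tate map $H^1(\BB,\Oh^+)\to\Omega^1(\BB)$ is
$\OO^+(\BB)$-linear and sends $\kappa(u)$ to $d\log u$
\cite[Lemma~3.24]{Sch13}. Its image is bounded, and its kernel is killed
by a power of $p$ \cite[Theorem~8.3]{BMS}.
\end{enumerate}

\begin{proposition}\label{prop:linear}
For all large $k$, independently of $\tilde y$, every
$(g,\gamma)\in\Pi_k$ satisfies
\[
 \log g\equiv e(\gamma)\pmod{p^{k+N-2}\mathfrak l}.
\]
\end{proposition}

\begin{proof}
All implied constants below are independent of $k$ and $\tilde y$. A unit
on $\BB_k$ with value $1$ at $y$ is congruent to $1$ modulo $p^{10}$ on
$\BB_{k+10}$, so it is a $p^8$-th power there. For large $n$, the group
$G_n/G_{n+8}$ is abelian of exponent $p^8$. By (B1),
$\Pi_k\subset G_n\times\Gamma_n$ then implies
$\Pi_{k+10}\subset G_{n+8}\times\Gamma_{n+8}$. The same argument handles
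the first finitely many layers one at a time. Therefore
\[
 \Pi_k\subset G_n\times\Gamma_n,\qquad n=\lceil3k/4\rceil,
\]
for large $k$. For $\sigma=(g,\gamma)\in\Pi_k$, equation
\eqref{eq:period} gives
\[
 \sigma P=\Bigl(1-\log g+\sum_j\gamma_j\Theta_j+O(p^{2n})\Bigr)P.
\]
In particular $P$ is invariant on $\wt\BB_k$ up to $O(p^n)$. The torsion
of $H^1(\BB,\Oh^+)$ is bounded, so there is a matrix $P_0$ over
$\OO(\BB_k)$ with $P=P_0+O(p^n)$. Write $PP_0^{-1}=1+b$, so that
$b=O(p^n)$. The matrices $\Theta'_j=P_0P^{-1}\Theta_jPP_0^{-1}$ are
defined over $\OO(\BB_k)$ and equal $\Theta_j+O(p^n)$. For
$\mu(\sigma)=\log g-e(\gamma)$ we obtain
\begin{equation}\label{eq:mu}
 \mu(\sigma)=\sum_j\gamma_j(\Theta_j'-e_j)-(\sigma b-b)+O(p^{2n}).
\end{equation}

Put $M=\lfloor5k/4\rfloor$, so that $2n-M$ and $M-k$ both tend to
infinity. Let $\lambda$ be a coordinate function on $\mathfrak l$, extended
linearly to all matrices. By the Baker--Campbell--Hausdorff formula,
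$\lambda\mu$ is a homomorphism $\Pi_k\to\Z/p^M$. Write its class as
$\kappa(u)$, with $u(y)=1$. The character $\gamma_j$ has class
$\kappa(T_j)$. So \eqref{eq:mu} shows that
\[
 \kappa(u)-\sum_ja_j\kappa(T_j)\in p^MH^1(\BB_k,\Oh^+),
 \qquad a_j=\lambda(\Theta'_j-e_j).
\]
Here $\|a_j\|\le|p|^N$ by \eqref{eq:adapted}, and $\|d\log T_j\|=|p|^k$ in
the rescaled coordinates. By (B2), $\|d\log u\|\le|p|^{k+N}$ for large
$k$. Integrating, we get $\|\log u\|\le|p|^{k+N+1}$ on $\BB_{k+1}$. Thus
$u$ is a $p^{k+N-1}$-th power on $\BB_{k+1}$, and $\lambda\mu$ vanishes
modulo $p^{k+N-1}$ on $\Pi_{k+1}$. This is the assertion for $k+1$.
\end{proof}

\subsection{Trace elements in the tilt}
Put $V_{m,\infty}=(\wt V/G_m)\times_VV_\infty$. Tilting and perfection
preserve rational subsets and finite \'etale covers. So the tilt of
$V_{m,\infty}$ is the completed perfection of an affinoid which is finite
\'etale over a rational subset of the torus over $C^\flat$ with
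coordinates $T_j^\flat$. Let $\mathbf E_m\subset A^\flat$ be the ring of
this affinoid. The extension $\mathbf E_{m+1}/\mathbf E_m$ is Galois with
group $G_m/G_{m+1}=p^m\mathfrak l/p^{m+1}\mathfrak l$. Write
\[
 \partial_j=T_j^\flat\,\partial/\partial T_j^\flat,\qquad
 \|f\|=|\varpi|^{v(f)},\qquad u_m=p^{m+2-N}.
\]

\begin{lemma}\label{lem:cauchy}
For large $m$, all $f\in\mathbf E_{m+1}$ and all $\gamma\in\Gamma_m$,
\[
 v(\partial_jf)\ge v(f)-u_m,\qquad
 v\bigl(\gamma f-\exp(-e(\gamma))f\bigr)\ge v(f)+\tfrac9{10}p^m.
\]
\end{lemma}

\begin{proof}
It suffices to bound the values at each $C'$-point $\tilde y$. Let
$y_\infty$ be its image in $V_\infty$, and put $k=m+3-N$, so that
$u_m=p^{k-1}$. Consider the connected rational subset
\[
 \mathbb D=\{|T_j^\flat/T_j^\flat(y_\infty)-1|\le|\varpi|^{u_m},\
 1\le j\le d\}
\]
of the perfectoid torus over $C'$. On $\mathbb D$, a $p^{k-1}$-th root of
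$T_j/T_j(y)$ is congruent to $1$ modulo $p$. So $\mathbb D$ lies over
$\BB_k$, and is contained in the connected component
$\wt\BB_k/(\Pi_k\cap G)$ of $\BB_k\times_VV_\infty$. By
Proposition~\ref{prop:linear}, $\Pi_k\cap G\subset G_{m+1}$. Hence this
component lifts to $V_{m+1,\infty}$, and we get a lift
$s:\mathbb D\to V_{m+1,\infty}$ through the image of $\tilde y$.

For $\gamma\in\Gamma_m$ we have $v(\epsilon^{\gamma_j}-1)\ge p^m$, so
$y_\infty\gamma\in\mathbb D$. Thus $s(y_\infty\gamma)$ is the image of
$\tilde y\cdot(g,\gamma)$ for some $(g,\gamma)\in\Pi_k$. By
Proposition~\ref{prop:linear} again, $g\equiv\exp e(\gamma)$ modulo
$G_{m+1}$.

The tilt of $\mathbb D$ is the perfection of a polydisc of radius
$|\varpi|^{u_m}$. Since $\mathbf E_{m+1}$ is \'etale over the torus,
$f\circ s$ is an ordinary convergent power series on that polydisc, of
norm at most $\|f\|$. The Cauchy inequalities bound $\partial_jf$ at
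$\tilde y$ by $|\varpi|^{-u_m}\|f\|$, and
$(\exp e(\gamma),\gamma)f-f$ at $\tilde y$ by
$|\varpi|^{p^m-u_m}\|f\|$. Finally, $u_m\le p^m/10$ and $G$ acts by
isometries.
\end{proof}

Let $\Xi_m$ be a set of representatives for $\Gamma_m/\Gamma_{m+1}$.

\begin{lemma}\label{lem:AS}
For large $m$ there is $\tau_m\in\mathbf E_{m+1}$ with
\[
 \sum_{\gamma\in\Xi_m}\exp(-e(\gamma))\,\tau_m=1,\qquad
 v(\tau_m)\ge-\tfrac1{10}p^m.
\]
\end{lemma}

\begin{proof}
By additive Hilbert~90, there are $y_1,\dots,y_d\in\mathbf E_{m+1}$ such
that $\exp(p^m\sum a_ie_i)$ sends $y_j$ to $y_j+a_j$ for all
$a_i\in\Zp$. Every $f\in\mathbf E_{m+1}$ is uniquely
$\sum f_a^p\,(T^\flat)^a$, with $a\in\{0,\dots,p-1\}^d$. The operator
$\psi(f)=f_0$ is additive, commutes with $G$ and fixes $\mathbb F_p$.
So $\psi(y_j)$ has the same property as $y_j$. Since
$\psi(f)^p=\prod_j(1-\partial_j^{p-1})f$, Lemma~\ref{lem:cauchy} gives
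\[
 p\,v(\psi f)\ge v(f)-d(p-1)u_m.
\]
After applying $\psi$ sufficiently often, we have
$v(y_j)\ge-(d+1)u_m$. Put $\tau_m=\prod_j(-y_j^{p-1})$. The identity
follows from $\sum_{a\in\mathbb F_p}(y+a)^{p-1}=-1$, and the bound from
\eqref{eq:N}.
\end{proof}

\begin{proposition}\label{prop:smooth}
The tower $\wt S$ is perfectoid near $x$.
\end{proposition}

\begin{proof}
Fix $m_1$ such that the last two lemmas hold for $m\ge m_1$. For
$n\ge m_1$ put
\[
 t_n=\prod_{m_1\le m<n}\tau_m\in\mathbf E_n,\qquad
 w_n=\sum_{\gamma\in\Xi_{m_1}+\dots+\Xi_{n-1}}\gamma t_n,
\]
with $t_{m_1}=w_{m_1}=1$. Then $v(t_n)\ge-p^n/10$ and
$v(t_{n+1})\ge-p^n/5$. The group $G_n$ fixes $t_n$, and
$t_{n+1}=t_n\tau_n$. So the two lemmas give
\[
 v(\gamma t_n-t_n)\ge\tfrac45p^n\quad(\gamma\in\Gamma_n),\qquad
 v\Bigl(\sum_{\gamma\in\Xi_n}\gamma t_{n+1}-t_n\Bigr)\ge\tfrac7{10}p^n.
\]
The second inequality shows by induction that $v(w_n-1)>0$.

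Let $\Lambda=A^{\flat+}/\varpi^{1/2}$. By the first inequality,
$t=\varpi^{1/5}t_n^{1/p^n}$ defines an element of $\Lambda^{\Gamma_n}$,
and $w_n^{1/p^n}$ defines a unit of $\Lambda^{\Gamma_{m_1}}$. The trace of
$t$ under $\Gamma_{m_1}/\Gamma_n$ is $\varpi^{1/5}w_n^{1/p^n}$. When a
finite group acts on a ring, every trace kills the higher cohomology.
Hence $\varpi^{1/5}$ kills
\[
 H^i(\Gamma_{m_1},\Lambda)
 =\varinjlim_nH^i(\Gamma_{m_1}/\Gamma_n,\Lambda^{\Gamma_n})\qquad(i>0).
\]
By \eqref{eq:CL} and Lemma~\ref{lem:test}, the pullback of $\wt V$ to the
finite \'etale cover $V_\infty/\Gamma_{m_1}$ is affinoid perfectoid.
Corollary~\ref{cor:descent} finishes the proof.
\end{proof}

\subsection{Joining the strata}
\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
We may assume that $S$ is reduced. By Proposition~\ref{prop:smooth}, which
is trivial in dimension zero, the tower is perfectoid near every point of
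$S\setminus Z_1$. By induction on $l$, the tower $\wt Z_1$ is perfectoid
near every point of $Z_1$.

Let $x\in Z_1$. Choose an affinoid neighbourhood $U'$ of $x$ in $S$ and
equations $f_i$ for $Z_1\cap U'$. Choose a Laurent neighbourhood
$U\subset U'$ of $x$, contained in the interior of $U'$, such that the
tower over $U\cap Z_1$ is affinoid perfectoid. Let $W=U(|f_i|\ge r)$. Each
$w\in W$ has an affinoid neighbourhood $N\subset U'$ in $S$ with $\wt N$
affinoid perfectoid. Then $N\cap W$ is a Laurent domain in $N$ and a
neighbourhood of $w$ in $W$. So $\wt W$ is affinoid perfectoid by
Lemma~\ref{lem:wide}, and $\wt U$ is affinoid perfectoid by
Lemma~\ref{lem:zariski}.
\end{proof}

\section{Sen-null discs have finite monodromy}
This section contains the proof of Theorem~\ref{intro:disc}. Let $X$ be a
connected smooth projective complex variety with fundamental group $\pi$.
We identify $\C$ with $C$ through $\iota$. By GAGA, $\Phi$ then produces
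complex algebraic Higgs bundles.

\begin{definition}\label{def:bad}
Let $J_{m,a}\subset\Hom(\pi,\GL_m)$ be the reduced locally closed
$\Q$-subvariety of absolutely irreducible representations $V$ whose space
of cocycles $Z^1(\pi,V)$ has dimension $a$. A prime $p$ lies in
$\Bad(\pi,n)$ if, for some $m\le n^2$ and some $a$, an irreducible
component of $J_{m,a}\otimes\overline\Q_p$ contains no representation
with values in $\GL_m(\overline\Z_p)$.
\end{definition}

This set is finite. There are finitely many geometric components, and a
$\overline\Q$-point on each is integral at almost all primes.

\begin{theorem}\label{thm:disc}
Let $f:Y\to X$ be a morphism from a connected smooth projective variety.
Let $\Delta\to Y$ be a holomorphic disc with Zariski dense image, whose
composite with $f$ is Sen-null. If $\rho:\pi\to\GL_n(\C)$ satisfies
\eqref{eq:star}, then $\rho(\pi_1(Y))$ is finite.
\end{theorem}

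We fix $f$ and $\Delta$ for the whole section, with $\dim Y>0$. Let
$\mathcal R$ be the category of $C$-representations of $\pi$ whose
composition factors can be conjugated into groups
$\GL_m(\overline\Z_p)$.

\begin{lemma}\label{lem:R}
Every $W\in\mathcal R$ is a quotient of $\sigma\otimes C$ for some
$\sigma:\pi\to\GL_r(\Zp)$. Hence $\Phi(W)$ is defined, and its Higgs
field vanishes on $\Delta$.
\end{lemma}

\begin{proof}
Let $I\subset\Qp[\pi]$ be the annihilator of the composition factors of
$W$. As $\pi$ is finitely generated, each $\Qp[\pi]/I^k$ is
finite-dimensional. Its composition factors are bounded, so it contains a
$\pi$-stable lattice. For large $k$, the module $W$ is a quotient of a sum
of copies of $(\Qp[\pi]/I^k)\otimes C$.
\end{proof}

\begin{lemma}\label{lem:hodge}
Let $Z$ be connected, smooth and projective, and let
$H\subset H^1(Z,\Q)$ be a sub-Hodge structure. If all forms in $H^{1,0}$
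vanish on a Zariski dense disc, then $H=0$.
\end{lemma}

\begin{proof}
The space $H$ is the pullback of $H^1$ of an abelian variety under a
morphism from $Z$. This morphism is constant on the disc, hence constant.
\end{proof}

\subsection{Reminders on harmonic bundles}
We use the following results of Corlette, Simpson and Goldman--Millson.
\begin{enumerate}[label=\textup{(H\arabic*)}]
\item Semisimple complex local systems $V$ correspond to polystable Higgs
bundles $E$ with vanishing rational Chern classes, and irreducible ones to
stable ones. Both classes, and the correspondence, are preserved by
pullback \cite[\S1]{Sim92}.
\item For a harmonic metric, write the flat connection as $D=D'+D''$, with
$D''=\bar\partial+\theta$ and $D'=\partial+\theta^*$. Put $D^c=D''-D'$.
The $D'D''$-lemma holds. The cohomology of each of $D$, $D^c$, $D''$ is
represented by the same harmonic forms. A $1$-form is harmonic exactly
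when $D'$ and $D''$ kill it. So $H^1(X,V)=H^1_\Dol(X,E)$, compatibly with
pullback \cite[\S2]{Sim92}.
\item If $(E,\theta)\simeq(E,c\theta)$ for all $c\in\C^\times$, then $V$
underlies a polarized complex variation of Hodge structure with
Kodaira--Spencer map $\theta$ \cite[Corollary~4.2]{Sim92}.
\item Stable Higgs bundles of rank $m$ with vanishing Chern classes,
framed at a point, have a fine moduli scheme $\mathsf R_m$ of finite type.
Formally at $E$, it is the product of the orbit of $E$ and the cone
\[
 Q_E=\{\alpha\in H^1_\Dol(X,\End E):[\alpha,\alpha]=0
 \text{ in }H^2_\Dol(X,\End E)\};
\]
see \cite{GM} and \cite[Theorem~10.4]{Sim94}.
\end{enumerate}

On $\End E$-valued forms, take minus the adjoint and then multiply the
component of type $(a,b)$ by $(-1)^b$. This is an antilinear automorphism
$\alpha\mapsto\alpha^\dagger$ of the graded Lie algebra of forms. It carries
$D''$ to $D'$ and $D'$ to $-D''$. So it preserves harmonic $1$-forms and,
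by the $D'D''$-lemma, the cone $Q_E$. On $1$-forms,
$\alpha^\dagger=(\alpha^{1,0})^*-(\alpha^{0,1})^*$. For a K\"ahler form
$\omega$ and $d=\dim X$, it follows that
\begin{equation}\label{eq:positive}
 \int_X\tr(\alpha\wedge\alpha^\dagger)\wedge\omega^{d-1}\ne0
 \qquad(\alpha\ne0).
\end{equation}

Let $\Sigma$ be an irreducible component of $(\mathsf R_m)_{\mathrm{red}}$.
Let $T\subset\Sigma$ be a smooth dense open subset meeting no other
component, and let $(E_t,\theta_t)$ be the universal family. For $t\in T$,
the reduced cone $Q_{E_t}$ is smooth by (H4), hence a linear subspace. The
image of the Kodaira--Spencer map $T_tT\to H^1_\Dol(X,\End E_t)$ consists
of unobstructed classes and has the same dimension. Therefore
\begin{equation}\label{eq:KS}
 \text{the Kodaira--Spencer map sends $T_tT$ onto $Q_{E_t}$.}
\end{equation}

\subsection{Variation of the spectral forms}
View $E_t$ as a coherent sheaf on the cotangent bundle $T^*X$, and let
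$X'_t$ be its reduced support. Each component of $X'_t$ is finite and
surjective over $X$. Let $\mathcal X'\subset T^*X\times T$ be the reduced
support of the family, let $\mathcal X\to\mathcal X'$ be a resolution, and
let $\eta$ be the pullback to $\mathcal X$ of the tautological $1$-form.
Shrink $T$ so that $\mathcal X\to T$ is smooth, each fibre $X_t$ is a
resolution of $X'_t$, and the sub-Hodge structures
\[
 H_t=\operatorname{im}\bigl(H^1(X'_t,\Q)\to H^1(X_t,\Q)\bigr)
\]
form a local system.

The holomorphic form $\eta_t=\eta|_{X_t}$ is closed. For $w\in T_tT$, the
form
\[
 \dot\eta(w)=(\tilde w\,\lrcorner\,d\eta)|_{X_t}
\]
is therefore independent of the local lift $\tilde w$ of $w$, and it is
holomorphic. It represents the Gauss--Manin derivative of $[\eta_t]$. Where
$X_t\to X$ is \'etale, it is the derivative in $t$ of the corresponding
eigenform of $\theta_t$.

\begin{lemma}\label{lem:spectral}
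One has $\dot\eta(T_tT)=H_t^{1,0}$.
\end{lemma}

\begin{proof}
The two pullbacks of $\eta_t$ to a resolution of $X_t\times_{X'_t}X_t$
agree, because both come from $T^*X$. By the degeneration of the weight
spectral sequence \cite[\S8]{De74}, $[\eta_t]$ lies in $H_t\otimes\C$.
Differentiating gives $\dot\eta(T_tT)\subset H^{1,0}_t$.

Let $q:X_t\to X$ be the projection. Let $\nu$ be the locally constant
function on $X_t$ giving the generic dimension of the generalized
eigenspace. It suffices to show that the pairing
\begin{equation}\label{eq:pairing}
 H_t^{0,1}\times\dot\eta(T_tT)\to\C,\qquad
 (b,\xi)\mapsto\int_{X_t}\nu\,b\wedge\xi\wedge q^*\omega^{d-1}
\end{equation}
has zero left kernel, since $\dim H_t^{0,1}=\dim H_t^{1,0}$.

Let $0\ne b\in H_t^{0,1}$, and lift it to $H^1(X'_t,\C)$. As $X'_t\to X$
is finite, the lift is represented on an open cover $(U_i)$ of $X$ by
locally constant functions $c_{ij}$ on $X'_t|_{U_i\cap U_j}$. These are
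linear combinations of idempotents, so they act on $E_t$ by holomorphic
endomorphisms commuting with $\theta_t$ and with each other. For a
partition of unity $(\varphi_j)$, the formula
\[
 \beta|_{U_i}=\sum_jc_{ij}\,\bar\partial\varphi_j
\]
defines a $D''$-closed $\End E_t$-valued form with $[\beta,\beta]=0$. Thus
$[\beta]\in Q_{E_t}$. Read on $X_t$, the same formula defines a smooth
scalar form representing $\pm b$ in $H^1(X_t,\OO)$.

We claim that $[\beta]\ne0$. Otherwise $c_{ij}=a_i-a_j$, for holomorphic
endomorphisms $a_i$ on $U_i$ commuting with $\theta_t$. The normalized
trace of $a_i$ on a generalized eigenspace is a holomorphic function on a
dense Zariski open subset of $q^{-1}U_i$. It is an average of eigenvalues
of $a_i$, hence locally bounded, so it extends to $q^{-1}U_i$. These
functions trivialize $(c_{ij})$ in $H^1(X_t,\OO)$, contradicting $b\ne0$.

By \eqref{eq:KS} there is $w\in T_tT$ with Kodaira--Spencer class
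$[\beta]^\dagger$. In a smooth trivialization of the family, this class is
represented by the derivative of $\bar\partial_t+\theta_t$ along $w$. Let
$\dot\theta$ be its $(1,0)$-part. By \eqref{eq:positive},
\[
 \int_X\tr(\beta\wedge\dot\theta)\wedge\omega^{d-1}\ne0.
\]
Near a general point of $X$, let $\mathsf e$ be the projector onto a
generalized eigenspace. Its derivative is off-diagonal, so
$\tr(\dot{\mathsf e}\,\theta)=0$. Differentiating
$\tr(\mathsf e\,\theta)=\nu\eta$ gives
$\tr(\mathsf e\,\dot\theta)=\nu\,\dot\eta(w)$. Hence the last integral is,
up to sign, the value of \eqref{eq:pairing} at $(b,\dot\eta(w))$.
\end{proof}

\begin{proposition}\label{prop:finite}
For each $m$, the irreducible $W\in\mathcal R$ of dimension $m$ have only
finitely many pullbacks $f^*W$ up to isomorphism.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:stable}, $\Phi(W)$ with any framing is a point of
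$\mathsf R_m$. Let $\Sigma$ be a component through it. We show that the
isomorphism class of $f^*E_t$ is constant on $\Sigma$. This suffices,
because $\mathsf R_m$ has finitely many components,
$f^*\Phi(W)=\Phi(f^*W)$, and $\Phi$ is fully faithful on $Y$.

\emph{Step 1: every $\theta_t$, $t\in\Sigma$, vanishes on $\Delta$.}
Restrict the universal family to an Artinian subscheme supported at
$\Phi(W)$, and view the result as a Higgs bundle on $X$. It is an iterated
extension of copies of $\Phi(W)$, so it lies in $\Phi(\mathcal R)$ by
Theorem~\ref{thm:heuer}. By Lemma~\ref{lem:R}, its Higgs field vanishes on
$\Delta$. Thus the value of the universal Higgs field on a tangent vector
of $\Delta$ vanishes on the formal neighbourhood of $\Phi(W)$. So it
vanishes on $\Sigma$.

\emph{Step 2: every $f^*\theta_t$ is nilpotent.}
Take a component of $\mathcal X'\times_XY$ dominating $Y\times T$. Choose a
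smooth $\mathcal Y$, projective and generically finite onto that
component, with a compatible map to $\mathcal X$. Let $t$ be general, and
let $Y_t$ be a connected component of the fibre of $\mathcal Y$. It is
smooth and generically finite over $Y$. We must show that $\eta$ vanishes
on $Y_t$.

Since $\Delta$ is Zariski dense, a subdisc $\Delta'$ lifts to the locus of
$Y_t$ where $\mathcal Y\to Y\times T$ is \'etale. The lift is Zariski dense
in $Y_t$, and it extends to $\Delta'\times T'$ for a neighbourhood $T'$ of
$t$. By Step~1, $\eta$ pulls back to zero on $\Delta'\times T'$. So all
$\dot\eta(w)$ vanish on $\Delta'$. By Lemmas~\ref{lem:spectral} and
\ref{lem:hodge}, $H_t$ maps to zero in $H^1(Y_t,\Q)$. As
$\eta_t\in H_t^{1,0}$, the form $\eta$ vanishes on $Y_t$.

\emph{Step 3: constancy.}
Choose a smooth curve $Z\subset Y$ with $\pi_1(Z)\to\pi_1(Y)$ surjective.
After shrinking $T$, the kernels of the powers of the Higgs field filter
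the family on $Z\times T$ by subbundles. Trivialize this filtered family
smoothly near $t$. By \eqref{eq:KS}, the pullback to $Z$ of any class in
$Q_{E_t}$ then has a representative whose $(0,1)$-part preserves the
filtration and whose $(1,0)$-part lowers it. Hence
$\int_Z\tr(\alpha\wedge\alpha')=0$ for all $\alpha,\alpha'\in Q_{E_t}$.
Take $\alpha$ harmonic and $\alpha'=\alpha^\dagger$. By
\eqref{eq:positive} on $Z$, we get $\alpha|_Z=0$.

So the morphism from $\Sigma$ to the moduli space of Higgs bundles on $Z$
has zero differential on $T$, and is constant. By (H1), the local systems
corresponding to the $E_t$, $t\in\Sigma$, are all isomorphic on $Z$, hence
on $Y$.
\end{proof}

\subsection{Companions and the semisimple case}
Let $\mathcal S_m$ be the set of isomorphism classes of the pullbacks
$f^*V$, where $V$ is an irreducible complex local system of rank $m$ on
$X$. For a prime $\ell$ and an isomorphism $\jmath:\C\to\C_\ell$, let
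$\mathcal S_m(\jmath)$ be the subset obtained from those $V$ for which
$\jmath V$ is conjugate into $\GL_m(\overline\Z_\ell)$.
Proposition~\ref{prop:finite} says that $\mathcal S_m(\iota)$ is finite.
The case $m=1$ shows that
\begin{equation}\label{eq:b1}
 H_1(Y,\Q)\to H_1(X,\Q)\text{ is zero.}
\end{equation}

Spread out $f$ to a morphism of smooth projective schemes, with
geometrically connected fibres, over a finitely generated subring of $\C$.
The following statement is proved in \cite[\S2.2]{dJE}, using Gaitsgory's
theorem on de Jong's conjecture.

\begin{theorem}[de Jong--Esnault]\label{thm:dJE}
Let $M$ be the moduli scheme, over a ring of algebraic integers, of
absolutely irreducible local systems on $X$ of given rank and given
determinant of finite order. There is an open subscheme
$M^\circ\subset M_{\mathrm{red}}$, dense in the generic fibre, with the
following property. Let $z\in M^\circ$ be a closed point of residue
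characteristic $\ell'\ge3$. Let $s$ be a closed point of the base, of
residue characteristic sufficiently large in terms of $z$. Then $z$ lifts
to a $\overline\Z_{\ell'}$-local system which comes by specialization from
a lisse sheaf on $X_s$, after a finite extension of the residue field
of $s$.
\end{theorem}

\begin{lemma}\label{lem:companions}
The set $\mathcal S_m$ is finite, and $\mathcal S_m(\jmath)=\mathcal S_m$
for every $\ell$ and $\jmath$.
\end{lemma}

\begin{proof}
We show that if $\mathcal S_m$ has at least $k$ elements, then so does
$\mathcal S_m(\jmath)$. Both assertions follow, on taking first
$\jmath=\iota$.

Let $V_1,\dots,V_k$ be irreducible with pairwise distinct pullbacks. These
are semisimple, so their characters are distinct. By \eqref{eq:b1}, the
characters of $H_1(X,\Z)/\mathrm{torsion}$ are trivial on $Y$. Twisting by
them, we may assume that each $\det V_i$ has finite order. Let $M_i$ be the
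corresponding moduli schemes. In their product, the condition that the
characters on $\pi_1(Y)$ be pairwise distinct is open, and it holds at a
complex point. So it holds at a closed point of $\prod M_i^\circ$ of
residue characteristic $\ell'\ge3$.

Apply Theorem~\ref{thm:dJE} with one point $s$, of characteristic different
from $\ell$. We get geometrically irreducible lisse
$\overline\Q_{\ell'}$-sheaves $\mathcal V_i$ on $X_s$ which are pairwise
nonisomorphic on the geometric fibre $Y_{\bar s}$. After constant twists,
their determinants have finite order. They are then pure of weight zero,
and they have $\overline\Q_\ell$-companions $\mathcal V'_i$
\cite{Laf,De12,Dri}.

Pure lisse sheaves are geometrically semisimple, and the cohomology of
$\mathcal V_i^\vee\otimes\mathcal V_j$ on $Y_{\bar s}$ in degree $a$ is
pure of weight $a$ \cite{De80}. So
$\dim\Hom_{Y_{\bar s}}(\mathcal V_i,\mathcal V_j)$ is the number of poles
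on the unit circle of $L(Y_s,\mathcal V_i^\vee\otimes\mathcal V_j,t)$. This
number is the same for the companions, and likewise on $X_s$. Hence the
$\mathcal V_i'$ are geometrically irreducible and pairwise nonisomorphic on
$Y_{\bar s}$. The specialization maps on fundamental groups are surjective,
so the $\mathcal V'_i$ give $k$ elements of $\mathcal S_m(\jmath)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disc} for semisimple $\rho$]
Let $\mathbb V$ be the direct sum of the elements of $\mathcal S_m$. We show
that its monodromy group $\Lambda$ is finite.

First, the Higgs field of $\mathbb V$ vanishes on $\Delta$. For irreducible
$W\in\mathcal R$, let $W'$ be the irreducible complex local system
corresponding to $\Phi(W)$ under (H1). Since $\Phi$ is fully faithful on
$Y$, the rule $f^*W\mapsto f^*W'$ is a well-defined injection
$\mathcal S_m(\iota)\to\mathcal S_m$. It is bijective by
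Lemma~\ref{lem:companions}. Now apply Lemma~\ref{lem:R}.

Second, $\Lambda$ is discrete. The group $\operatorname{Aut}(\C)$ permutes
$\mathcal S_m$, so the character of $\mathbb V$ is rational. By
Lemma~\ref{lem:companions} it is integral at every prime. The trace form
on the semisimple algebra $\C\Lambda\subset\End\mathbb V$ is nondegenerate.
So $\Lambda$ lies in the lattice dual to a basis of $\C\Lambda$ chosen from
$\Lambda$.

Third, scaling Higgs fields on $X$ gives an action of $\C^\times$ on the
finite set $\mathcal S_m$. It is trivial because $\C^\times$ is divisible.
By (H3), $\mathbb V$ underlies a polarized complex variation of Hodge
structure. As $\Lambda$ is discrete, the period map
$Y\to\Lambda\backslash\mathcal D$ is a holomorphic map of complex spaces.
It is constant on $\Delta$, and its fibres are algebraic by Chow's theorem.
So it is constant. Then $\Lambda$ fixes a point of the period domain
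$\mathcal D$. It is thus discrete and relatively compact, hence finite.
\end{proof}

\subsection{The unipotent part}
Assume now that $p\notin\Bad(\pi,n)$. By the semisimple case and
Lemma~\ref{lem:companions}, we may replace $Y$ by a finite \'etale cover on
which all irreducible local systems $V$ on $X$ of rank at most $n^2$ become
trivial. The disc lifts to this cover.

\begin{proposition}\label{prop:H1}
For all such $V$, the map $H^1(X,V)\to H^1(Y,f^*V)$ is zero.
\end{proposition}

\begin{proof}
Let $H(V)\subset H^1(Y,\C)$ be the span of the images of $H^1(X,V)$ under
all morphisms $f^*V\to\C$. Let $H$ be the sum of all $H(V)$. We must show
that $H=0$. The space $H$ is stable under $\operatorname{Aut}(\C)$, so it
is defined over $\Q$.

For the stable Higgs bundle $E$ corresponding to $V$, define in the same way
\[
 H(E)\subset H^1_\Dol(Y,\OO)=H^1(Y,\OO)\oplus H^0(Y,\Omega^1).
\]
By (H2), the Hodge decomposition identifies $H(E)$ with $H(V)$. Scaling
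the Higgs field of $E$ scales the second summand. So $H$ is a sub-Hodge
structure.

On each $J_{m,a}$ the cocycles form a vector bundle. So the condition that
$H(V)$ lie in a given subspace is Zariski closed. On each component of
$J_{m,a}\otimes\overline\Q_p$, the integral representations form a nonempty
$p$-adically open set, hence a Zariski dense one. Therefore $H$ is already
spanned by the $H(W)$ with $W\in\mathcal R$.

By Theorem~\ref{thm:heuer}, $\Phi$ induces linear isomorphisms on extension
groups,
\[
 H^1(X,W)\simeq H^1_\Dol(X,\Phi(W)),\qquad
 \phi:H^1(Y,C)\simeq H^1_\Dol(Y,\OO),
\]
and they commute with pullback and pushout. Thus $\phi(H(W))=H(\Phi(W))$.
It follows that $\phi(H)\subset H$, and equality holds by dimension. So $H$
is spanned by the $H(\Phi(W))$ with $W\in\mathcal R$. A class in
$H^1_\Dol(X,\Phi(W))$ defines an extension lying in $\Phi(\mathcal R)$, whose
Higgs field vanishes on $\Delta$. Hence all forms in $H^{1,0}$ vanish on
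$\Delta$, and $H=0$ by Lemma~\ref{lem:hodge}.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:disc}]
We use the formality argument of \cite[\S3]{Sim92}. Let $V_1,\dots,V_l$ be
the composition factors of $\rho$, with harmonic metrics. Write the flat
connection of $\rho$ as $D+\alpha$ on $\bigoplus V_i$, where
$\alpha=\sum_{k\ge1}\alpha_k$ and $\alpha_k$ maps $V_i$ to $V_{i-k}$.
Flatness reads
\begin{equation}\label{eq:MC}
 D\alpha_k=-\sum_{0<i<k}\alpha_i\wedge\alpha_{k-i}.
\end{equation}
We may arrange that $D^c\alpha=0$. Indeed, suppose that $D^c\alpha_i=0$ for
$i<k$. By \eqref{eq:MC}, $D^c\alpha_k$ is $D$-closed, so it equals
$D^cD\varphi$ for some $\varphi$. The gauge transformation $1-\varphi$
replaces $\alpha_k$ by $\alpha_k-D\varphi$ and fixes the earlier terms.

Now $\alpha$ is the sum of a harmonic form and a $D^c$-exact form. The
irreducible summands of $\Hom(V_i,V_j)$ have rank at most $n^2$. By
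Proposition~\ref{prop:H1} and (H2), the harmonic part pulls back to zero.
So $f^*\alpha$ is $D^c$-exact. If $f^*\alpha_i=0$ for $i<k$, then
$f^*\alpha_k$ is also $D$-closed. It is then $DD^c$-exact of degree one,
hence zero. By induction $f^*\alpha=0$, so $\rho$ is trivial on our finite
cover of $Y$.
\end{proof}

\section{Perfectoid universal covers}
We now combine Theorems~\ref{thm:criterion} and~\ref{thm:disc}. We keep
$X$, $p$ and $\iota$, and fix a representation $\rho$ satisfying
\eqref{eq:star}.

\subsection{Construction of the torsor}
\begin{proposition}\label{prop:torsor}
Let $X'\to X$ be a connected finite \'etale cover. Let $s:X'\to S$ be a
surjection onto a proper algebraic space, inducing an isomorphism on
\'etale fundamental groups. Suppose that $s\circ f$ is constant whenever
$f:Y\to X'$ is a morphism from a connected smooth projective variety with
$\rho(\pi_1(Y))$ finite. Then $S_p$ has a perfectoid torsor under a compact
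$p$-adic Lie group.
\end{proposition}

\begin{proof}
Each $\sigma:\pi\to\GL_r(\Zp)$ gives a torsor on $X'$, which descends to
$S$. Let $Z\subset S$ be an irreducible closed subspace. We claim that for
some $\sigma$ the torsor has surjective Sen map on a smooth dense open
subscheme of $Z$.

Choose a smooth irreducible locally closed $Z'\subset X'$ which is \'etale
over a smooth dense open subscheme of $Z$. Let $N_\sigma$ be the space of
rational vector fields on $Z'$ killed by the Higgs field of
$\Phi(\sigma\otimes C)$. It is a finite-dimensional vector space over
$\C(Z')$, and $N_{\sigma\oplus\sigma'}=N_\sigma\cap N_{\sigma'}$. So one
$N_\sigma$ is contained in all the others.

Suppose that it contains a nonzero vector field. Integrating this field
near a point where it is regular and nonzero gives a nonconstant
holomorphic disc in $Z'$, whose image in $X$ is Sen-null. Let $Y$ be a
resolution of the Zariski closure of the disc in $X'$. A subdisc lifts to
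$Y$ with Zariski dense image. By Theorem~\ref{thm:disc}, $\rho(\pi_1(Y))$
is finite. So $s$ is constant on the disc, although $Z'\to Z$ is \'etale.
This contradiction shows that $N_\sigma=0$.

After shrinking $Z'$, the Higgs field of $\Phi(\sigma\otimes C)$ is thus
injective on every tangent space of $Z'$. By Theorem~\ref{thm:heuer}(1),
the Sen map is surjective on $Z'_p$. Hence it is surjective on the image of
$Z'_p$ in $Z_p$, which proves the claim.

Noetherian induction gives a finite stratification of $S$ by smooth schemes
and a representation $\sigma$ for each stratum. The torsor attached to
their direct sum has surjective Sen map on every stratum. It is perfectoid
by Theorem~\ref{thm:criterion}.
\end{proof}

\begin{theorem}\label{thm:large}
If $\rho$ is large, then $X_p$ has a perfectoid torsor under a compact
$p$-adic Lie group, and $X_p^\un$ is a perfectoid space.
\end{theorem}

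\begin{proof}
Apply Proposition~\ref{prop:torsor} with $S=X'=X$. We may take the group
of the torsor to be the closure of $\sigma(\pi)$. Then $X_p^\un$ is a
profinite \'etale cover of the torsor, so it is perfectoid as well.
\end{proof}

\subsection{Comparison with the complex universal cover}
\begin{theorem}\label{thm:shaf}
Suppose that $\rho$ is faithful.
\begin{enumerate}
\item There are a finite \'etale cover $X'\to X$ and a surjection
$X'\to S$ with connected fibres onto a normal proper algebraic space, both
independent of $p$, such that $S^\un_p$ is perfectoid and
\[
 X_p^\un=(X'_p)^\diamond\times_{S_p^\diamond}S_p^\un.
\]
\item $X_p^\un$ is perfectoid if and only if $X^\un$ is Stein.
\end{enumerate}
\end{theorem}

\begin{proof}
By Selberg's lemma, $\pi$ has a torsion-free subgroup $\pi'$ of finite
index. Put $X'=X^\un/\pi'$. By \cite{EKPR}, $X^\un$ is holomorphically
convex. Let $X^\un\to S^\un$ be its Cartan--Remmert reduction, a proper
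surjection with connected fibres onto a normal Stein space. The group
$\pi'$ acts properly discontinuously on $S^\un$, hence freely. The quotient
$S$ is a compact normal complex space dominated by $X'$, so it is
Moishezon. By \cite[Theorem~7.3]{Art}, $S$ is a proper algebraic space and
$s:X'\to S$ is algebraic.

The map $\pi'\to\pi_1(S)$ is surjective because $s$ is proper with
connected fibres. It is injective because $X^\un=X'\times_SS^\un$. This
also gives the displayed formula. Let $f:Y\to X'$ have
$\rho(\pi_1(Y))$ finite. Then $\pi_1(Y)$ has trivial image in $\pi'$, so
$f$ lifts to $X^\un$. Its composite with the map to the Stein space
$S^\un$ is constant. Proposition~\ref{prop:torsor} therefore applies, and
$S_p^\un$ is a profinite \'etale cover of a connected perfectoid torsor.
This proves (1).

If $X^\un$ is Stein, then $s$ is an isomorphism and $X_p^\un$ is perfectoid.
Otherwise $s$ has a fibre of positive dimension. Then there is a
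nonconstant map $Y\to X$ from a smooth projective curve which is trivial on
fundamental groups. So $Y_p^\diamond$ lifts to $X_p^\un$. Suppose that
$X^\un_p$ were perfectoid. A small closed disc $\BB\subset Y_p$ would then
map into an affinoid perfectoid open subset.

We have $\OO^\flat(\BB)=C^\flat$. Indeed, a nonzero function on $\BB$ with
$p^k$-th roots for all $k$ is a unit. Its logarithmic derivative has norm
at most $|p|^k$ for all $k$, so the function is constant. The $C$-points of
an affinoid perfectoid space are separated by $\OO^\flat$. Hence all
$C$-points of $\BB$ would have the same image in $X_p$, a contradiction.
This proves (2).
\end{proof}

\end{document}
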